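# Robust Estimation of Covariance Matrices: the Polynomial Price of Efficient Computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sample of a random vector in $\mathbb R^d$ with four finite moments is observed after an adversary has replaced a fraction $\varepsilon$ of it. The covariance matrix can be estimated with error of order $\sqrt\varepsilon$, but the known polynomial-time estimators lose a power of $d$. The task behind this loss is to bound the fourth moments of all linear forms, that is, to approximate the $2\to4$ norm of a matrix. We prove that, under Gap-ETH, time $d^t$ does not suffice to approximate this norm within $d^{c/(t\log^2t)}$. Under ETH, polynomial time does not suffice for the factor $d^{1/(\log\log d)^{b}}$. The previous bound was about $2^{\sqrt{\log d}}$. Consequently, a power of $d$ is unavoidable for every efficient covariance estimator that is accurate under bounded kurtosis and cannot be inflated by outliers. For sum-of-squares relaxations we obtain a polynomial gap unconditionally. The proofs rest on an exact formula that expresses a $2\to4$ norm through the independence number of a graph.

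## 1. Introduction

This paper concerns the computational cost of estimating a covariance matrix $\Sigma$ from data that are both heavy-tailed and corrupted. We are given $n$ independent copies of a random vector in $\mathbb R^d$ whose one-dimensional marginals have bounded kurtosis, and up to $\varepsilon n$ of them have been replaced by arbitrary vectors. We ask how accurate an estimator can be if it must run in polynomial time.

Robust estimation goes back to Tukey (1960) and Huber (1964), and the statistical side of this problem is now well understood. Following Mendelson and Zhivotovskiy (2020), Abdalla and Zhivotovskiy (2022) and Oliveira and Rico (2022) constructed estimators whose operator norm error is of the optimal order $\sqrt\varepsilon\|\Sigma\|$ for large $n$. No efficient algorithm is known for computing them. The tractable estimators of Minsker (2018) and Minsker and Wang (2022) have error bounds in which a power of the effective rank multiplies the deviation parameter or the contamination level.

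Efficient estimators with dimension-free error exist when the fourth moments admit a sum-of-squares certificate (Kothari, Steinhardt and Steurer, 2018). This is the case for sub-Gaussian distributions (Diakonikolas et al., 2024) and log-concave distributions (Storozhenko, 2026). Under bounded kurtosis alone, one is led to approximate a $2\to4$ norm. Hopkins and Tiegel (2026) do so within $d^{1/8}$ and derive robust estimators from their algorithm.

The known lower bounds are far smaller. The strongest that we know of is due to Barak et al. (2012), who build on Harrow and Montanaro (2013). Under the exponential time hypothesis (ETH), it excludes factors up to about $2^{\sqrt{\log d}}$. Hopkins and Li (2019) relate constant-factor barriers in robust estimation to small-set expansion, and Cherapanamjeri et al. (2020) give evidence of hardness for median-of-means methods. These results leave open whether a subpolynomial loss is possible.

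We show that it is not, for the $2\to4$ norm, under the gap version of ETH. We then deduce a polynomial lower bound for covariance estimators whose output cannot be inflated by outliers. This requirement costs nothing statistically, and truncation estimators satisfy it. We do not know whether it can be dropped from the lower bound.

Section 2 fixes the notation and the complexity hypotheses. Section 3 formulates the problem and states the main results, and Section 4 treats sum-of-squares relaxations. Section 5 describes the reduction. All proofs are in the supplementary material.

## 2. Preliminaries

### 2.1 Fourth moments

We write $|v|$ for the Euclidean norm and $\preceq$ for the semidefinite order. For a random vector $X$, set
$$M(X)=\sup_{|v|=1}\mathbb E\langle X,v\rangle^4 .$$
If $X$ is a uniformly chosen row of a matrix $A$ with $n$ rows, then $M(X)=\|A\|_{2\to4}^4/n$, where $\|A\|_{2\to4}=\max_{|v|=1}\|Av\|_4$.

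The *kurtosis* $\kappa$ of a centered random vector $X$ is the least constant such that $\mathbb E\langle X,v\rangle^4\le\kappa(\mathbb E\langle X,v\rangle^2)^2$ for all $v$.

### 2.2 Complexity hypotheses

Algorithms may be randomized, with error probability at most $1/3$. A *formula* is a conjunction of $m$ clauses with three literals each. It is *$\delta$-unsatisfiable* if no assignment satisfies more than $(1-\delta)m$ clauses.

**ETH** (in the form given by Impagliazzo, Paturi and Zane, 2001). For some $c>0$, satisfiability cannot be decided in time $2^{cm}$.

**Gap-ETH** (Dinur, 2016; Manurangsi and Raghavendra, 2017). For some $c,\delta>0$, satisfiable formulas cannot be distinguished from $\delta$-unsatisfiable ones in time $2^{cm}$.

We also use the PCP theorem of Dinur (2007). For some constants $\delta,b_0>0$, a formula with $m_0$ clauses can be transformed in polynomial time into a formula with at most $m_0(\log m_0)^{b_0}$ clauses. The new formula is satisfiable if the original one is, and $\delta$-unsatisfiable otherwise.

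## 3. Problem formulation and main results

Let $Z_1,\dots,Z_n$ be i.i.d. with a centered distribution $P$ on $\mathbb R^d$ whose covariance matrix satisfies $\Sigma_P\preceq2I$. We observe $Y_1,\dots,Y_n$, where $Y_i=Z_i$ for all but at most $\varepsilon n$ indices. The remaining $Y_i$ are chosen by an adversary who sees the sample.

The two directions of error behave differently. Variance carried by rare events cannot be recovered, so underestimation is controlled only under a moment assumption. Overestimation can be prevented without one: in dimension one, it suffices to discard the largest $\varepsilon n$ squares. The following definition records both requirements.

**Definition 1.** An estimator $\widehat\Sigma$ has *error level* $\rho$ if, for every $P$ as above and every adversary:

- **(U)** $\widehat\Sigma\preceq\Sigma_P+\rho I$ with probability at least $0.9$;
- **(L)** if $P$ has kurtosis at most $4$, then $\widehat\Sigma\succeq\Sigma_P-\rho I$ with probability at least $0.9$.

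Our benchmark is the following elementary fact, in which the sample size is not optimized.

**Proposition 1.** *Let $0<\varepsilon<1/2$ and $n\ge20d^4/\varepsilon^3$. There is an estimator with error level $27\sqrt\varepsilon$. Discarding the observations of large norm gives a polynomial-time estimator with error level $22\sqrt{\varepsilon d}$.*

### 3.1 Main results

The first result shows that some power of $d$ must separate the two bounds. We say that an estimator has *exponent* $t$ if it uses at most $d^t$ observations and runs in time at most $L^t$ on inputs of length $L$.

**Theorem 1.** *Fix $a>0$ and let $\varepsilon=d^{-a}$.*

1. *Assume Gap-ETH. For every $t$ there is $\gamma>0$ such that no estimator of exponent $t$ has error level $d^{\gamma}\sqrt\varepsilon$ for all large $d$.*
2. *Assume ETH. There is a constant $b$ such that no estimator of finite exponent has error level $d^{1/(\log\log d)^{b}}\sqrt\varepsilon$ for all large $d$.*

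The proof is in Section A.5.

**Remark 1.** No polynomial number of additional observations removes the loss. The hard distributions have effective rank at least $d/2$, so the loss is also a power of the effective rank. The proof uses (L) only for uncorrupted samples. It does use (U) for distributions whose kurtosis may exceed $4$, so it does not cover estimators that promise nothing outside the bounded-kurtosis class.

Theorem 1 is deduced from a hardness result for the $2\to4$ norm. Call a rational $d\times d$ matrix *admissible* if $d$ is a power of two, its entries have at most $d$ binary digits, and its uniformly chosen row $X$ satisfies $\mathbb EXX^T\preceq I$.

**Theorem 2.** *Consider the problem of distinguishing admissible matrices with $M(X)\le1$ from those with $M(X)\ge d^\gamma$.*

1. *Assume Gap-ETH. There is $c>0$ such that, for every $t\ge2$, the problem with $\gamma=c/(t\log^2t)$ cannot be solved in time $d^t$.*
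2. *Assume ETH. There is a constant $b$ such that the problem with $\gamma=(\log\log d)^{-b}$ cannot be solved in polynomial time.*

*In particular, under Gap-ETH no polynomial-time algorithm approximates the $2\to4$ norm within $d^{o(1)}$.*

The proof is in Section A.4.

**Remark 2.** The theorem has two further consequences.

1. The bounded kurtosis assumption cannot be checked efficiently, even crudely. Multiply $X$ by a random sign and add an independent vector of random signs. The result has kurtosis at most $4$ in the first case and at least $d^\gamma/4$ in the second (take $\beta=1$ in (A.2)).
2. $M(X)$ is the injective norm of the tensor $\mathbb EX^{\otimes4}$. By the Cauchy–Schwarz inequality it is also the largest expectation of $\mathbb E[XX^T\otimes XX^T]$ in a product state. The same hardness factors therefore hold for injective tensor norms and for the best separable state problem.

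The main new ingredient is an identity. Let $W_1,\dots,W_N$ be independent copies of a symmetric random variable $W$ with $\mu_2=\mathbb EW^2$ and $\mu_4=\mathbb EW^4<\infty$. Put
$$h=\max_{0\le x\le1}\big[(1-x)^2+6\mu_2\,x(1-x)+\mu_4x^2\big]\ge1. \tag{3.1}$$
For $A\subseteq\{1,\dots,N\}$ write $W^A=\prod_{i\in A}W_i$. Given a graph $G$ on $\{1,\dots,N\}$, let $X_G$ be the vector with coordinates $W^A$, where $A$ ranges over the independent sets of $G$, including the empty set. Let $\alpha(G)$ be the largest size of an independent set.

**Theorem 3.** *If $\mu_4\ge3\mu_2^2$, then $M(X_G)=h^{\alpha(G)}$ for every graph $G$.*

The proof is in Section A.2.

**Remark 3.** The vector $X_G$ is too long to be used directly. However, we can choose $W$ so that $h\approx1+\tau^2$, while nearly all of the fourth moment comes from sets of size $O(\tau N)$. Keeping only these sets gives dimension $\exp(O(\tau\log(1/\tau)N))$. A gap of order $N$ in $\alpha(G)$ becomes a factor $\exp(\Omega(\tau^2N))$. For fixed $\tau$, this factor is a power of the dimension.

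**Remark 4.** Theorem 3 is an analogue of the theorem of Motzkin and Straus (1965), and its proof adapts their method of shifting mass between two vertices. Nesterov (2003) used their theorem to prove that exact polynomial optimization on the sphere is NP-hard. Amplifying a gap by indexing coordinates with subsets is the birthday argument of Chen and Drucker (2010) and Aaronson, Impagliazzo and Moshkovitz (2014). Manurangsi (2017) applied it to subsets of nearly linear size for the densest subgraph problem, and our choice of scales follows his.

## 4. The case of sum-of-squares relaxations

For the relaxation that underlies most efficient robust estimators, no complexity hypothesis is needed. Let $t\ge4$ be even. A *pseudo-expectation of degree $t$* is a linear functional $\widetilde{\mathbb E}$ on polynomials of degree at most $t$, with $\widetilde{\mathbb E}1=1$ and $\widetilde{\mathbb E}g^2\ge0$. It *satisfies* $p=0$ if it vanishes on all multiples of $p$ of degree at most $t$.

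Let $M_t(X)$ be the largest value of $\widetilde{\mathbb E}\,[\mathbb E\langle X,v\rangle^4]$ over pseudo-expectations of degree $t$ in $v$ that satisfy $|v|^2=1$. No sum-of-squares proof of degree $t$ can certify an upper bound on $M(X)$ smaller than $M_t(X)$.

**Theorem 4.** *There is $c>0$ such that, for every even $t\ge4$, there are finitely supported random vectors $X$ of arbitrarily large dimension $d$ with*
$$M_t(X)\ge d^{\,c/(t\log t)}\,M(X).$$

The proof is in Section A.6. Earlier lower bounds for this relaxation, with smaller gaps, were obtained by Harrow, Natarajan and Wu (2019).

## 5. The reduction

For $0<\tau\le1/200$, let $\theta=\sqrt{4(1+\tau)/3}$ and
$$\mathbb P(W=\theta)=\mathbb P(W=-\theta)=\tfrac18,\qquad \mathbb P(W=0)=\tfrac34. \tag{5.1}$$
Then $\mu_2=(1+\tau)/3$ and $\mu_4=4\mu_2^2$, so Theorem 3 applies. Let $X_{G,k}$ consist of the coordinates of $X_G$ with $|A|\le k$. Fix a map $\phi:\mathbb F_8\to\{-1,0,1\}$ that takes each of the values $\pm1$ exactly once.

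**Algorithm 1.** The input is a formula with $m$ clauses and rational numbers $\delta\in(0,1)$ and $\tau_0\in[2/m,1/200]$.

1. Form the graph $G$ whose $N=3m$ vertices are the occurrences of literals. Join two occurrences if they lie in the same clause or negate each other.
2. Choose $\theta$ with $O(\log(1/\tau_0))$ binary digits so that $\tau=3\theta^2/4-1\in[\tau_0/2,\tau_0]$. Set $k=\lceil40\tau N\rceil$.
3. Let $\ell$ be the least integer with $8^\ell>\sum_{j<4k}\binom Nj7^j$. Choose greedily $c_1,\dots,c_N\in\mathbb F_8^\ell$ so that any $4k$ of them are linearly independent.
4. For each $y\in\mathbb F_8^\ell$, write down as a row the value of $X_{G,k}$ at $W_i=\theta\phi(\langle c_i,y\rangle)$.
5. Divide all entries by $2^j$, where $j\ge0$ is the least integer with $16^j\ge h^{\lfloor(1-\delta)m\rfloor}$.
6. Repeat all rows equally often and add zero columns to obtain a $D\times D$ matrix, where $D=2^{\lceil800\,\tau_0\log(1/\tau_0)\,m\rceil}$.

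**Proposition 2.** *Algorithm 1 runs in time polynomial in $D$ and the input length, and outputs an admissible matrix. Its random row $X$ satisfies $M(X)\le1$ if the formula is $\delta$-unsatisfiable, and*
$$M(X)\ge\exp(\delta\tau_0^2m/8)/256$$
*if the formula is satisfiable.*

The proof is in Section A.3.

# Supplementary material

## A. Proofs of the main results

### A.1 Technical tools

Let $x_*$ attain the maximum in (3.1), and put
$$F_r=\prod_{i=1}^r\big(\sqrt{1-x_*}+\sqrt{x_*}\,W_i\big).$$
Its vector of coefficients has norm one, and $\mathbb EF_r^4=h^r$ by independence. The first lemma is the standard induction from the theory of hypercontractivity (Bonami, 1970).

**Lemma 1.** *Let $W$ be symmetric and $f=\sum_{A\subseteq\{1,\dots,r\}}v_AW^A$. Then $\mathbb Ef^4\le h^r|v|^4$.*

*Proof.* The case $r=0$ is trivial. For $r\ge1$, write $f=f_0+W_rf_1$, where $f_0,f_1$ do not involve $W_r$ and have coefficient vectors $v_0,v_1$. Symmetry, the Cauchy–Schwarz inequality and the induction hypothesis give
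$$\mathbb Ef^4=\mathbb Ef_0^4+6\mu_2\mathbb Ef_0^2f_1^2+\mu_4\mathbb Ef_1^4\le h^{r-1}\big(|v_0|^4+6\mu_2|v_0|^2|v_1|^2+\mu_4|v_1|^4\big).$$
By (3.1), the last bracket is at most $h|v|^4$. ∎

**Lemma 2.** *Let $W$ be as in (5.1). Then $\log h\ge\tau^2/2$. If $k\ge\max(1,40\tau r)$, then the part $F_{r,k}$ of $F_r$ of degree at most $k$ satisfies $\mathbb EF_{r,k}^4\ge h^r/16$.*

*Proof.* The function maximized in (3.1) equals $1+2\tau x-qx^2$, where
$$q=1+2\tau-\tfrac49(1+\tau)^2\in[5/9,1].$$
Hence $x_*=\tau/q\le1.8\tau$ and $h=1+\tau^2/q\ge1+\tau^2$, which gives the first claim.

Let $g_j$ be the homogeneous part of $F_r$ of degree $j$. For $j>k$, its coefficient vector has squared norm
$$\binom rjx_*^j(1-x_*)^{r-j}\le\Big(\frac{erx_*}{j}\Big)^j\le\Big(\frac{1.8e}{40}\Big)^j\le8^{-j}.$$
The variable $W/\sqrt2$ has second moment at most $1/3$ and fourth moment at most $1$, so its constant in (3.1) equals $1$. Viewing $g_j$ as a polynomial in the variables $W_i/\sqrt2$ multiplies its coefficients by $2^{j/2}$. Lemma 1 therefore yields $\|g_j\|_{L_4}\le2^{j/2}8^{-j/2}=2^{-j}$. Thus
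$$\|F_{r,k}\|_{L_4}\ge h^{r/4}-\sum_{j>k}2^{-j}\ge h^{r/4}-\tfrac12\ge\tfrac12h^{r/4}.\qquad∎$$

### A.2 Proof of Theorem 3

Taking the product $F_{\alpha(G)}$ over the vertices of a largest independent set shows that $M(X_G)\ge h^{\alpha(G)}$.

For the converse, call a vertex *active* for $v$ if it belongs to a set $A$ with $v_A\ne0$. Among the unit vectors that maximize $\mathbb E\langle X_G,v\rangle^4$, choose $v$ with the fewest active vertices. We claim that these vertices form an independent set.

Suppose that two active vertices $i,j$ are adjacent. No independent set contains both, so
$$\langle X_G,v\rangle=f_0+W_if_1+W_jf_2,$$
where $f_0,f_1,f_2$ involve neither $W_i$ nor $W_j$. Their coefficient vectors $v_0,v_1,v_2$ partition $v$, and $v_1,v_2\ne0$.

Replace $v_1$ by $\sqrt s\,v_1$ and $v_2$ by $\sqrt u\,v_2$. The new vector has norm one whenever $(s,u)$ lies on the segment
$$s,u\ge0,\qquad s|v_1|^2+u|v_2|^2=|v_1|^2+|v_2|^2,$$
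and this segment contains $(1,1)$. Integrating first over $W_i$ and $W_j$, we find that the new fourth moment is
$$\mathbb Ef_0^4+6\mu_2\,\mathbb E\big[f_0^2(sf_1^2+uf_2^2)\big]+3\mu_2^2\,\mathbb E(sf_1^2+uf_2^2)^2+(\mu_4-3\mu_2^2)\big(s^2\mathbb Ef_1^4+u^2\mathbb Ef_2^4\big).$$

Since $\mu_4\ge3\mu_2^2$, this is a convex function of $(s,u)$. Its value at one endpoint of the segment is therefore at least its value at $(1,1)$. At that endpoint $i$ or $j$ is inactive, and no new vertex has become active. This contradicts the choice of $v$.

So $\langle X_G,v\rangle$ involves at most $\alpha(G)$ variables. Lemma 1 and $h\ge1$ give $M(X_G)\le h^{\alpha(G)}$. ∎

### A.3 Proof of Proposition 2

*Size.* We have $\tau N\ge1$, so $40\tau N\le k\le41\tau N$ and $4k\le N$. The dimension of $X_{G,k}$ is at most
$$(eN/k)^k\le\tau^{-41\tau N}. \tag{A.1}$$
The number of rows in Step 4 is
$$8^\ell\le8\big(7eN/(4k)\big)^{4k}\le\tau^{-165\tau N}.$$
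Both numbers are at most $D$, and $8^\ell$ divides $D$. The entries have $O(\log D)$ digits.

In Step 3, each new vector must avoid the linear combinations of fewer than $4k$ earlier ones. There are fewer than $8^\ell$ of these, so the greedy choice succeeds. Every step takes time polynomial in $D$ and the input length.

*Moments.* For uniform $y$, any $4k$ of the variables in Step 4 are independent with law (5.1). Moments of $X_{G,k}$ of order at most four involve at most $4k$ variables, so they are the same as under full independence. In particular, the second moment matrix is diagonal with entries $\mu_2^{|A|}\le1$.

Theorem 3 gives the upper bound, and Lemma 2 the lower bound, in
$$h^{\alpha(G)}/16\le M(X_{G,k})\le h^{\alpha(G)}.$$
For the lower bound we used that the coefficient vector of $F_{r,k}$ has norm at most one.

*The gap.* By construction, $\alpha(G)$ is the largest number of simultaneously satisfiable clauses. Step 5 divides $M$ by $16^j$, where
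$$h^{\lfloor(1-\delta)m\rfloor}\le16^j\le16h^{(1-\delta)m}.$$
So $M(X)\le1$ in the $\delta$-unsatisfiable case, and $M(X)\ge h^{\delta m}/256$ in the satisfiable case. Finally, $\log h\ge\tau^2/2\ge\tau_0^2/8$. ∎

### A.4 Proof of Theorem 2

Fix $\delta$. If $\tau_0^2m$ is large enough, the lower bound in Proposition 2 is at least $D^{\gamma_*}$, where
$$\gamma_*=c_1\,\tau_0/\log(1/\tau_0)$$
and $c_1>0$ depends only on $\delta$.

*Part 1.* Take $\delta$ from Gap-ETH, and let $\tau_0$ be a rational number within a factor two of $c_2/(t\log t)$. Running Algorithm 1 and then an algorithm of time $D^t$ takes time
$$\exp\big(O(t\tau_0\log(1/\tau_0)m)\big)=\exp\big(O(c_2\log(1/c_2)m)\big),$$
with constants that do not depend on $t$. For small $c_2$, this is below the time bound in Gap-ETH. Also $\gamma_*\ge c/(t\log^2t)$ with $c>0$ independent of $t$. An algorithm for this exponent would thus refute Gap-ETH.

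*Part 2.* Apply Dinur's theorem to a formula with $m_0$ clauses. By repeating clauses, we may assume that the new formula has $m_0\le m\le m_0(\log m_0)^{b_0}$ clauses. Take $\tau_0$ of order $(\log m_0)^{-b_0-1}$. Then $\sqrt{m_0}\le\log D=o(m_0)$, and for large $m_0$,
$$\gamma_*\ge(\log m_0)^{-b_0-2}\ge(\log\log D)^{-b_0-3}.$$
A polynomial-time algorithm for $b=b_0+3$ would decide the original formula in time $2^{o(m_0)}$. ∎

### A.5 Proof of Theorem 1

Suppose that $\widehat\Sigma$ has exponent $t$ and error level $\rho=d^\gamma\sqrt\varepsilon$. Let $X$ be the random row of an admissible $D\times D$ matrix, with either $M(X)\le1$ or $M(X)\ge\Lambda=D^{\gamma_0}$. We use $\widehat\Sigma$ to decide which case holds.

Put $d=\lceil D^{1+1/a}\rceil$, so that $\varepsilon\le1/D$, and regard $X$ as a vector in $\mathbb R^d$. Put $\Lambda'=\Lambda/(1+\log D)$. We will choose $\gamma$ so that $\sqrt{\Lambda'}\ge100\,d^\gamma$.

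For each $\beta\in[\varepsilon/512,1/16]$ that is a power of $1/16$, let $Q_\beta$ be the law of
$$Y=\xi+\beta^{-1/4}\eta\,\sigma X. \tag{A.2}$$
Here $\xi$ is uniform on $\{-1,1\}^d$, $\sigma$ is a random sign, $\eta$ is Bernoulli with mean $\beta$, and all variables are independent. We can sample from $Q_\beta$, and we can compute its covariance matrix
$$\Sigma_\beta=I+\sqrt\beta\,\mathbb EXX^T\preceq2I.$$
Run the estimator on a sample from $Q_\beta$, and let $T_\beta$ be the largest eigenvalue of $\Sigma_\beta-\widehat\Sigma$.

**Case 1: $M(X)\le1$.** For a unit vector $v$, write $u=\sqrt\beta\,\mathbb E\langle X,v\rangle^2$. Then $\mathbb E\langle Y,v\rangle^2=1+u$ and
$$\mathbb E\langle Y,v\rangle^4=\mathbb E\langle\xi,v\rangle^4+6u+\mathbb E\langle X,v\rangle^4\le4+6u\le4(1+u)^2.$$
So every $Q_\beta$ has kurtosis at most $4$. By (L), each $T_\beta$ is at most $\rho$ with probability at least $0.9$.

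**Case 2: $M(X)\ge\Lambda$.** Choose a unit vector $v$ such that $f=\langle X,v\rangle$ has $\mathbb Ef^4\ge\Lambda$. Order its values on the rows as $|f_1|\ge\dots\ge|f_D|$. Since $\sum_{i\le D}1/i\le1+\log D$, some index $i$ satisfies $(i/D)f_i^4\ge\Lambda'$. Let $E$ be the event that the row is among the first $i$, and let $p=i/D$. Then
$$\mathbb E[f^2\mathbf 1_E]\ge pf_i^2\ge\sqrt{p\Lambda'}.$$

Let $\beta$ be the largest power of $1/16$ with $\pi:=\beta p\le\varepsilon/32$. Since $p\ge\varepsilon$, we have $\beta\le1/16$. Also $\beta\ge\pi>\varepsilon/512$, so $\beta$ is one of the values that we try.

Let $P$ be the law of $Y$ conditioned on the complement of $E\cap\{\eta=1\}$. It is centered, and
$$\Sigma_P=I+\frac{\sqrt\beta}{1-\pi}\,\mathbb E[XX^T\mathbf 1_{E^c}]\preceq2I.$$
Using $\mathbb Ef^2\le1$, $\sqrt{\Lambda'}\ge100d^\gamma$ and $\varepsilon\le\rho$, we obtain
$$v^T(\Sigma_\beta-\Sigma_P)v=\frac{\sqrt\beta\,\big(\mathbb E[f^2\mathbf 1_E]-\pi\,\mathbb Ef^2\big)}{1-\pi}\ge\sqrt{\pi\Lambda'}-\varepsilon\ge\frac{\sqrt{\varepsilon\Lambda'}}{23}-\varepsilon\ge3\rho.$$

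A sample from $Q_\beta$ can be produced from a sample from $P$ by replacing each observation independently with probability $\pi$. By Markov's inequality, more than $\varepsilon n$ observations are replaced with probability at most $1/32$. Hence (U) gives $\widehat\Sigma\preceq\Sigma_P+\rho I$ with probability at least $0.9-1/32>0.8$. On this event $T_\beta\ge2\rho$.

**Conclusion.** There are $O(\log d)$ values of $\beta$. Repeating each experiment $O(\log d)$ times and taking medians distinguishes the two cases. The total time is at most $D^T$, where $T\ge2$ depends only on $a$ and $t$.

For Part 1, take $\gamma_0=c/(T\log^2T)$ with $c$ from Theorem 2, and $\gamma=\gamma_0/(4+4/a)$. For Part 2, take $\gamma_0=(\log\log D)^{-b}$ with $b$ from Theorem 2, and $\gamma=(\log\log d)^{-b-1}$. In both cases $d^\gamma\le2D^{\gamma_0/4}$ for large $D$, and so $\sqrt{\Lambda'}\ge100d^\gamma$. This contradicts Theorem 2. ∎

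### A.6 Proof of Theorem 4

We use the following result of Grigoriev (2001) and Schoenebeck (2008). There is $c_1>0$ such that, for arbitrarily large $m$, there is a system of $m$ equations $z_iz_jz_l=\pm1$, each in three distinct variables, with two properties:

- no assignment of signs satisfies more than $3m/4$ of the equations;
- some pseudo-expectation of degree at least $c_1m$ satisfies all the equations and all the constraints $z_i^2=1$.

Let $G$ have $N=4m$ vertices, one for each equation and each assignment of its three variables that satisfies it. Join two vertices if they disagree on a variable. Then $\alpha(G)\le3m/4$.

Take $W$ as in (5.1) with $\tau=\min(1/200,c_1/500)/t$, and let $k=\lceil40\tau N\rceil$. For large $m$ we have $k\le m$ and $3kt\le c_1m$. Put $X=X_{G,k}$. By Theorem 3, $M(X)\le h^{3m/4}$.

For a vertex $u$, let $y_u(z)$ be the cubic polynomial that indicates its assignment. Modulo the constraints,
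$$y_u^2=y_u,\qquad y_uy_{u'}=0\ \text{ for adjacent }u,u',\qquad \sum_uy_u=m.$$
For independent sets $A$ with $|A|\le k$, define
$$v_A(z)=\lambda\,(1-x_*)^{(m-|A|)/2}\,x_*^{|A|/2}\prod_{u\in A}y_u(z).$$
Here $\lambda\ge1$ is the reciprocal of the norm of the coefficient vector of $F_{m,k}$.

The product $\prod_{u\in A}y_u$ vanishes modulo the constraints when $A$ is not independent. In $|v|^2$ and $\mathbb E\langle X,v\rangle^4$ we may therefore sum over all sets of size at most $k$. Both expressions then become symmetric polynomials in $y$.

Modulo $y_u^2=y_u$, a symmetric polynomial is a polynomial in $\sum_uy_u$ of no larger degree. So both expressions reduce to their values at a 0–1 vector with $m$ ones. These values are $1$ and $\lambda^4\mathbb EF_{m,k}^4$, and the latter is at least $h^m/16$ by Lemma 2.

A polynomial of degree $t$ in $v$ has degree at most $3kt\le c_1m$ in $z$, and none of the reductions above increases the degree. Substituting $v=v(z)$ thus gives a pseudo-expectation of degree $t$ in $v$ that satisfies $|v|^2=1$ and has value at least $h^m/16$. Therefore
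$$M_t(X)/M(X)\ge h^{m/4}/16\ge\exp(\tau^2m/8)/16.$$
By (A.1), the dimension satisfies $N\le d\le\tau^{-164\tau m}$. For large $m$, the ratio is at least $d^{c'\tau/\log(1/\tau)}$ with an absolute constant $c'>0$. This proves the theorem. ∎

## B. Proof of Proposition 1

Fix $R\le d/\sqrt\varepsilon$, and replace by zero every $Y_i$ and every $Z_i$ whose squared norm exceeds $R$. For the truncated clean sample, put
$$\Sigma_n=\frac1n\sum_iZ_iZ_i^T,\qquad M_n^{\rm cl}=\sup_{|v|=1}\frac1n\sum_i\langle Z_i,v\rangle^4.$$
Apply Chebyshev's inequality in the Frobenius norm. With probability at least
$$1-R^2/(n\varepsilon^2)-R^4/n\ge0.9,$$
the matrix $\Sigma_n$ is within $\varepsilon$ of its mean, and $n^{-1}\sum_iZ_i^{\otimes4}$ is within $1$ of its mean. We work on this event. Truncation decreases second moments, so $\Sigma_n\preceq\Sigma_P+\varepsilon I$.

If $P$ has kurtosis at most $4$, then $Z\sim P$ has $M(Z)\le16$ and $\mathbb E|Z|^4\le16d^2$. By the Cauchy–Schwarz and Markov inequalities, $\mathbb E\langle Z,v\rangle^2\mathbf 1\{|Z|^2>R\}\le16d/R$ for unit $v$. In this case,
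$$M_n^{\rm cl}\le17,\qquad \Sigma_n\succeq\Sigma_P-(16d/R+\varepsilon)I. \tag{B.1}$$

*The first estimator.* Take $R=d/\sqrt\varepsilon$. Among index sets $S$ of size $n-\lfloor\varepsilon n\rfloor$, choose one that minimizes
$$M_S=\sup_{|v|=1}\frac1n\sum_{i\in S}\langle Y_i,v\rangle^4,$$
and set
$$\widehat\Sigma=\frac1n\sum_{i\in S}Y_iY_i^T-\sqrt{\varepsilon M_S}\,I.$$
By the Cauchy–Schwarz inequality, the corrupted indices in $S$ contribute at most $\sqrt{\varepsilon M_S}\,I$ to the sum. Hence $\widehat\Sigma\preceq\Sigma_n$, which gives (U).

Some candidate set consists of uncorrupted indices, so $M_S\le M_n^{\rm cl}$. At most $2\varepsilon n$ clean vectors are missing from the sum. Under (B.1) we therefore have
$$\widehat\Sigma\succeq\Sigma_P-\big(16\sqrt\varepsilon+\varepsilon+\sqrt{34\varepsilon}+\sqrt{17\varepsilon}\big)I\succeq\Sigma_P-27\sqrt\varepsilon\,I.$$

*The second estimator.* Take $R=\sqrt{d/\varepsilon}$ and $\widehat\Sigma=n^{-1}\sum_iY_iY_i^T$. Then
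$$\Sigma_n-\sqrt{\varepsilon M_n^{\rm cl}}\,I\preceq\widehat\Sigma\preceq\Sigma_n+\varepsilon R\,I.$$
The upper bound gives (U), and the lower bound together with (B.1) gives (L), both with $\rho=22\sqrt{\varepsilon d}$. ∎
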